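\documentclass[twoside,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\na}{\nabla}
\newcommand{\Om}{\Omega}
\newcommand{\de}{\delta}
\newcommand{\ve}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\hP}{\hat\Psi}
\newcommand{\sw}{\mathsf w}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\title{Finite-time blow-up of axisymmetric flows without swirl\\ for the 3D inhomogeneous Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

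\begin{document}
\maketitle

\begin{abstract}
Axisymmetric Navier--Stokes flows without swirl in $\R^3$ are globally regular when the density is constant, for every force in $L^2_tH^1_x$. We show that this fails for variable density. In the whole space and in symmetric bounded domains, we construct a strong solution in this class which blows up in finite time. The initial velocity is smooth, the initial density (which contains vacuum) lies in $W^{1,q}$ for any prescribed $q<\infty$, and the force is a damping which is arbitrarily small in $L^2_tH^1_x$. The singularity is nearly as strong as the energy inequality permits: $\na u\notin L^{2+\beta}_tL^2_x$ for any prescribed $\beta>0$. The density stays below $r^{1-\beta}$, where $r$ is the distance to the axis, whereas a bound by $Cr$ excludes blow-up. The proof encodes a chain of hydraulic circuits in the initial density. Its main ingredient is a self-closing valve, obtained from a periodic cell problem and justified by a relative energy estimate.
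\end{abstract}

\section{Introduction}

A viscous incompressible fluid with density $\rho$, velocity $u$ and pressure $P$ is governed by
\begin{equation}\label{ns}
\left\{\begin{array}{l}
\rho_t+\dv(\rho u)=0,\\
(\rho u)_t+\dv(\rho u\otimes u)-\Delta u+\na P=\rho f,\\
\dv u=0,
\end{array}\right.
\end{equation}
for $t\ge0$ and $x\in\Om$. We write $r=(x_1^2+x_2^2)^{1/2}$ and $z=x_3$. The domain $\Om$ is either $\R^3$, or a smooth bounded domain which contains the origin and is invariant under rotations about the $z$-axis and under $z\mapsto-z$. The initial and boundary conditions are
\begin{equation}\label{ic}
\rho|_{t=0}=\rho_0,\qquad \rho u|_{t=0}=\rho_0u_0,\qquad u=0\ \text{ on $\partial\Om$ or at infinity}.
\end{equation}

For constant density, Ladyzhenskaya \cite{La} and Ukhovskii and Yudovich \cite{UY} proved that axisymmetric flows without swirl in $\R^3$ are regular for all time, whatever the size of the data. Forces in $L^2_tH^1_x$ are covered by Leonardi, M\'alek, Ne\v cas and Pokorn\'y \cite{LMNP}, and rougher ones by Abidi \cite{A}. The proofs rest on the equation for the azimuthal vorticity divided by $r$, which has no stretching term. Outside this class, OpenAI \cite{O} recently announced blow-up under a smooth force, based on a swirling vortex with oscillatory perturbations; see also Lei and Ren \cite{LR}.

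For variable density, Ladyzhenskaya and Solonnikov \cite{LS} constructed strong solutions, globally in two dimensions and locally in three. Global weak solutions with vacuum are due to Simon \cite{S} and Lions \cite{L}. Strong solutions with vacuum were studied by Choe and Kim \cite{CK}, Li \cite{Li}, and Danchin and Mucha \cite{DM}. In two dimensions the theory has reached the energy level. For densities bounded away from zero, Lions' weak solutions are regular and unique, as shown by Hao, Shao, Wei and Zhang \cite{HSWZ} in the plane and by Wang \cite{W} in bounded domains.

It is natural to ask whether the axisymmetric theorem, like the planar one, survives a variable density. Abidi and Zhang \cite{AZ} proved that it does when $\|(\rho_0^{-1}-1)/r\|_{L^\infty}$ is small, and Chen, Fang and Zhang \cite{CFZ} allowed a small swirl. Guo, Wang and Xie \cite{GWX} treated large data with vacuum outside a cylinder, where the axis is absent. For the inviscid system, Chen, Deng, Luo and Yin \cite{CDLY} recently obtained blow-up of the vorticity. To our knowledge, the viscous problem with large data in a domain containing the axis has remained open. In this paper we give a negative answer, in the class of forces covered by the homogeneous theorem.

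We first fix some notation. Let $C^\infty_{0,\sigma}$ be the space of solenoidal test fields and $D^1_\sigma$ its completion for $\|\na u\|_{L^2}$. A function is \emph{symmetric} if it depends only on $(r,|z|)$. A vector field is \emph{symmetric} if it equals $u_r(r,z)e_r+u_z(r,z)e_z$, with $u_r$ even and $u_z$ odd in $z$. In particular it has no swirl. If it is also solenoidal, then near the origin
\[
u=\na^*\psi\triangleq r^{-1}(-\partial_z\psi\,e_r+\partial_r\psi\,e_z),\qquad \psi|_{r=0}=\psi|_{z=0}=0 .
\]
We always assume that
\begin{equation}\label{data}
0\le\rho_0\le1,\quad \rho_0\in H^1\text{ has bounded support},\quad u_0\in D^1_\sigma,\quad f\in L^2(0,\infty;D^1_\sigma).
\end{equation}

\begin{definition}{\rm
A solution of \eqref{ns}--\eqref{ic} on $[0,T)$ is \emph{strong} if $0\le\rho\le1$ and, for every $T'<T$,
\[
\rho\in C([0,T'];L^1),\quad u\in L^\infty(0,T';D^1_\sigma),\quad \na^2u,\ \na P,\ \sqrt\rho\,u_t,\ \sqrt t\,\na u_t\in L^2(0,T';L^2).
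\]}
\end{definition}

There is a unique maximal strong solution (Lemma \ref{local}). Our main result is the following.

\begin{theorem}\label{tm1}
For every $\beta\in(0,\frac12)$ there are symmetric data satisfying \eqref{data}, supported in $\{|x|\le\beta\}$, with
\[
\rho_0\in W^{1,1/\beta}(\Om)\cap C^\infty(\Om\setminus\{0\}),\qquad u_0\in C^\infty_{0,\sigma},\qquad \|f\|_{L^2(0,\infty;H^1)}\le\beta,
\]
such that the strong solution has a finite lifespan $T$ and
\begin{equation}\label{blow}
\int_0^T\|\na u\|_{L^2}^{2+\beta}\,dt=\infty .
\end{equation}
Moreover, on $\Om\times[0,T)$ we have $\rho\le r^{1-\beta}$, and $\rho f=-\gamma\rho u$ for some function $\gamma\ge0$.
\end{theorem}

The exponent in the bound on the density cannot be raised to one.

\begin{theorem}\label{tm2}
If an axisymmetric strong solution with data satisfying \eqref{data} has a finite lifespan $T$, then $\sup_{t<T}\|\rho(t)/r\|_{L^\infty}=\infty$.
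\end{theorem}

\begin{remark}
If $\Om=\R^3$ and $\rho_0$ is replaced by $1$, the same $u_0$ and $f$ give a global regular solution \cite{LMNP}. The energy inequality gives $\na u\in L^2(0,T;L^2)$. By \eqref{blow}, this time exponent cannot be improved for Lions' weak solutions in three dimensions, even in the absence of swirl.
\end{remark}

\begin{remark}
The force never does positive work. It only keeps the very small structures in the density at rest until shortly before they are used. We do not obtain blow-up with $f=0$, or with a density bounded away from zero.
\end{remark}

Let us explain the construction. The idea of a circuit which passes energy abruptly to a smaller copy of itself is due to Tao \cite{T}, who realized it for an averaged Navier--Stokes equation. Here the circuit is made of the fluid. Very heavy rings act as \emph{walls}, on each of which $\psi$ is almost constant. A thin empty \emph{gap} between two walls acts as a resistance, and a \emph{slug} of moderate density acts as a mass. The wall values of $\psi$ then solve a linear system of ODEs. We choose one whose last mass acquires more momentum than the first one received. It is a mechanical version of the passive networks with gain larger than one found by Epstein \cite{E}.

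The nonlinear element is a \emph{valve}, a channel filled with fine layers of fluid and vacuum and with rows of heavy rods. The layers are slightly tilted, so the flow moves the empty layers into the rods. The channel then closes suddenly, and the momentum goes to the next circuit. The fraction of energy transmitted does not depend on how sudden the closing is, and this is the reason for \eqref{blow}. We justify the valve by the relative energy method (see \cite{CSV} for its use in weak-strong uniqueness). To localize the estimates we show that the circuits stay separated by vacuum, by combining the Brezis--Gallouet inequality \cite{BG} with the estimate of Foias, Guillop\'e and Temam \cite{FGT}.

Section \ref{s2} collects the local theory and some elementary lemmas. In Section \ref{s3} we build the data and derive the a priori estimates. The theorems are proved in Section \ref{s4}, and Appendix \ref{app} treats the cell problem.

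\section{Preliminaries}\label{s2}

For $f=0$ the next lemma is the local theory of \cite{CK,Li}. We recall the estimates in order to show that no time derivative of $f$ is needed.

\begin{lemma}\label{local}
Under \eqref{data} there is a unique maximal strong solution. It is symmetric if the data are. If its lifespan is finite, then $\|\na u\|_{L^2}$ is unbounded. Moreover,
\begin{equation}\label{h1}
\frac d{dt}\|\na u\|_{L^2}^2+c\|\na^2u\|_{L^2}^2+c\|\sqrt\rho u_t\|_{L^2}^2\le C\|\sqrt\rho u\|_{L^\infty}^2\|\na u\|_{L^2}^2+C\|\sqrt\rho f\|_{L^2}^2 .
\end{equation}
For symmetric data, the same holds with $f=\mathcal Bu$, where $\mathcal B$ is a bounded linear operator on the symmetric fields of $D^1_\sigma$.
\end{lemma}

\begin{proof}
Testing by $u_t$ and using the Stokes estimate gives \eqref{h1}. Since $\|u\|_{L^\infty}^2\le C\|\na u\|_{L^2}\|\na u\|_{H^1}$, this bounds $\|\na u\|_{L^2}$ for a short time. The field $\tilde u=u_t-f$ is an admissible test function, and $\rho\tilde u+\rho u\cdot\na u=\Delta u-\na P$. Differentiate in time, test by $\tilde u$, and integrate $\rho_t=-\dv(\rho u)$ by parts. While $\|\na u\|_{L^2}$ is bounded, this gives
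\[
\frac d{dt}\|\sqrt\rho\tilde u\|_{L^2}^2+\|\na\tilde u\|_{L^2}^2\le C(1+\|\na^2u\|_{L^2}^2)(1+\|\sqrt\rho\tilde u\|_{L^2}^2)+C\|\na f\|_{L^2}^2 .
\]
The usual Galerkin scheme therefore yields a strong solution. It satisfies $\sqrt t\,\na^2u\in L^2_tL^6_x$, hence $\na u\in L^1_tL^\infty_x$ and $\rho\in L^\infty_tH^1_x$.

If $(\rho',u')$ is another strong solution, then $\|(\rho-\rho')(t)\|_{L^{3/2}}\le C\sqrt t\,\|\na(u-u')\|_{L^2(0,t;L^2)}$. As $\sqrt t(\tilde u+u\cdot\na u)\in L^2_tL^6_x$, the energy estimate for $u-u'$ and Gronwall's inequality give uniqueness.
\end{proof}

Let $[u]$ denote the $C^{1/2}$ seminorm of $u$, extended by zero, so that $[u]\le C\|\na u\|_{H^1}$. We use the following form of the Brezis--Gallouet inequality.

\begin{lemma}\label{bg}
Let $u$ be axisymmetric, $r(x)>0$ and $\bar r=\min\{r(x),1\}$. Let $E$ be the solid torus generated by the meridian disc of center $x$ and radius $\bar r/2$. For every $k\ge1$,
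\[
|u(x)|\le C\bar r^{-1/2}\big(\sqrt k\,\|\na u\|_{L^2(E)}+\|u\|_{L^6(E)}\big)+C2^{-k}[u].
\]
\end{lemma}

\begin{proof}
Compare the averages of $|u|$ over the meridian discs of radii $\bar r/2$ and $4^{-k}\bar r/2$. Their difference is at most $C\sqrt k$ times the planar Dirichlet norm of $|u|$. The first average is at most $C\bar r^{-1/2}\|u\|_{L^6(E)}$, and the second differs from $|u(x)|$ by at most $C2^{-k}[u]$.
\end{proof}

\begin{lemma}\label{cont}
Suppose that a strong solution on $[0,T)$, $T<\infty$, satisfies $\|\sqrt\rho u\|_{L^\infty}^2\le k\,\mathfrak a(t)+C4^{-k}[u]^2$ for all $k\ge1$. Then $\sup_{t<T}\|\na u\|_{L^2}$ is bounded in terms of $T$, the data and $\|\mathfrak a\|_{L^1(0,T)}$.
\end{lemma}

\begin{proof}
Let $Z=2+\|\na u\|_{L^2}^2$. If $\|\na^2u\|_{L^2}\ge C'Z^{3/2}$ with $C'$ large, the first term on the right of \eqref{h1} is absorbed by the left side. Otherwise take $k=C\log Z$. In both cases $Z'\le C(1+\mathfrak a)Z\log Z+C\|\sqrt\rho f\|_{L^2}^2$.
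\end{proof}

Finally, we introduce the linear circuit. For $\mu>1$ let $\mathsf M$, $\mathsf R$ be the positive definite matrices of the following forms on $\R^8$:
\begin{equation}\label{MR}
\begin{aligned}
\mathsf M[\xi]&=\sum_{j=1}^4\mu^j\xi_j^2+\mu^5(\xi_5-\xi_6)^2+\mu^5\xi_6^2+\mu^6\xi_7^2+\mu^7\xi_8^2,\\
\mathsf R[\xi]&=\xi_2^2+\sum_{j=1}^4\mu^j(\xi_j-\xi_{j+1})^2+\mu^5(\xi_5-\xi_7)^2+\mu^5(\xi_6-\xi_7)^2+\mu^6(\xi_7-\xi_8)^2 .
\end{aligned}
\end{equation}
Let $G(t)$ be the last component of $e^{-t\mathsf R\mathsf M^{-1}}\mathsf e_1$, and put $F(t)=\mu^{-7}\int_0^tG$.

\begin{lemma}\label{net}
There are $\mu>1$, $g>1$ and a compact interval $\cI\subset(0,\infty)$ with the following property. For $\Pi\in\cI$, the function $\Pi|F|$ first reaches $1$ at a time $\tau=\tau(\Pi)$ which depends continuously on $\Pi$. At that time $F(\tau)>0$, and $g^{-1}\Pi G(\tau)$ lies in the interior of $\cI$.
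\end{lemma}

\begin{proof}
As $\mu\to\infty$, the coefficients of $\dot p=-\mathsf R\mathsf M^{-1}p$ converge to those of
\[
\begin{gathered}
\dot p_1=-p_1,\qquad \dot p_j=p_{j-1}-p_j\ \ (j=2,3,4),\qquad \dot p_5=p_4-2p_5-p_6,\\
\dot p_6=-p_5-p_6,\qquad \dot p_7=3p_5+2p_6-p_7,\qquad \dot p_8=p_7 .
\end{gathered}
\]
So $G\to G_\infty$ in $C^1_{\rm loc}$, where the Laplace transform of $G_\infty$ is
\[
\frac1{(1+\lambda)^5}\cdot\frac{3\lambda+1}{\lambda(\lambda^2+3\lambda+1)} .
\]
Let $\lambda_0=(3-\sqrt5)/2$. The second factor is the transform of $1-(\lambda_0^{-1}e^{-t/\lambda_0}-\lambda_0e^{-\lambda_0t})/\sqrt5\ge0$. Thus $G_\infty>0$ for $t>0$. The residue at $-\lambda_0$ is positive because $3\lambda_0>1$, so $G_\infty$ tends to $1$ from above. It therefore has a maximum larger than $1$.

Fix $t_*$ slightly to the left of a maximum point, and then $\mu$ large. We obtain
\[
g\triangleq G(t_*)>1,\qquad 0<\frac{G'(t_*)F(t_*)}{gF'(t_*)}<1,\qquad |F|<F(t_*)\ \text{ on }[0,t_*).
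\]
The map $\Pi\mapsto g^{-1}\Pi G(\tau(\Pi))$ fixes $1/F(t_*)$, and its derivative there lies in $(0,1)$. Take for $\cI$ a small interval around this point.
\end{proof}

\section{A priori estimates}\label{s3}

Fix $\mu,g,\cI$ as in Lemma \ref{net}, and let $\tau_0=\max_{\cI}\tau$. The remaining parameters are chosen in the order
\[
B,\quad\omega,\quad\eta,\quad\theta,\quad R_*,\quad\ka,\quad a,\quad n_0 .
\]
Here $B,R_*,n_0$ are large and the others are small, each in terms of $\beta$ and of the preceding ones. A constant $C_\mu$ depends only on $\mu,g,\cI$. A constant $C_*$ is independent of $\ka,a,n_0$, and $C$ is independent of $n_0$. We write $o(1)$ for quantities tending to $0$ as $n_0\to\infty$. All of these are uniform in time and in the indices $m\ge n_0$ and $N$ below.

\subsection{Construction of the data}

The density is a sum of \emph{levels} $m\ge n_0$. Put
\[
T_m=\theta^m,\qquad \de_m=g^{-m/2},\qquad L_m^3=\de_m^{-25}(\eta\theta)^m .
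\]
When working at level $m$ we write $\de=\de_m$, $\ve=\de^{25}$, $\nu=\de^{27}$, $s=\de^{10}$. In \emph{$m$-units}, length, time, velocity and density are measured in
\[
L_m,\qquad T_m,\qquad \ve L_m/T_m,\qquad T_m/(\nu L_m^2)=(g/\eta)^mL_m .
\]
The units of the stream function, of the time integral of the pressure and of the energy are then $\eta^m$, $g^m$ and $(g\eta)^m$. System \eqref{ns} becomes
\begin{equation}\label{sc}
\rho_t+\ve u\cdot\na\rho=0,\qquad \rho(u_t+\ve u\cdot\na u)-\nu\Delta u+\na P=\rho f .
\end{equation}
Sets are described in the quadrant $\{r>0,\,z>0\}$, and integrals are taken with respect to $r\,dr\,dz$.

\medskip\noindent{\bf The cell.}
On the torus $\mathbb T=(\R/a\mathbb Z)\times(\R/8\mathbb Z)$, the \emph{rods} are the discs of radius $a/4$ centered at $(0,j\ka^4)$, $0\le j\le2\ka^{-4}$. Set
\[
\nu_0=\ka^5/96,\qquad A=a^{-3/4},\qquad D=\log(1/a),\qquad e=(\sqrt{1-A^{-2}},\,A^{-1}).
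\]
Let $\sigma_0(y_2)\in[0,D]$ be smooth, with $|\sigma_0'|\le2D^2$. It vanishes on the \emph{slot} $[-1-2\ka,-1-\ka]$ and equals $D$ at distance at least $1/D$ from it.

\medskip\noindent{\bf One level.}
In $m$-units, level $m$ has nine polygonal \emph{walls} $W_1,\dots,W_9$, joined as follows. In (a) and (b), a term $c\,\xi_i^2$ is read as $c(\xi_i-\xi_j)^2$, with the plane $z=0$ in the role of $W_j$ and with $\xi_j=0$.
\begin{itemize}
\item[(a)] For each term $c(\xi_i-\xi_j)^2$ of $\mathsf M$ there is a \emph{slug}. It is a fixed rectangle $[r_1,r_2]\times[z_1,z_2]$ with horizontal sides on $W_i$ and $W_j$. Its density is $c(z_2-z_1)/\log(r_2/r_1)$.
\item[(b)] For each term $c(\xi_i-\xi_j)^2$ of $\mathsf R$ there is a \emph{gap} of resistance $c$. It is an empty rectangle between $W_i$ and $W_j$, of fixed length and of width $h\simeq\de^9$. The width is determined by $12\nu h^{-3}\int r^{-1}dl=c$, where the integral is along the gap. For the gap on the plane, $12$ is replaced by $3$.
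\item[(c)] A gap of resistance $R_*$, the \emph{gate}, lies between $W_9$ and the first wall of level $m+1$.
\item[(d)] The \emph{valve} $V$ is a rectangle centered on $r=1$, with vertical sides on $W_8$ and $W_9$. Its width is $d$ and its height is $d/\de$, where
\[
\ell=(\nu/\de\nu_0)^{1/2}\simeq\de^{13},\qquad d=\ve/(A\ell)\simeq\de^{12}.
\]
We place the periodic cell in $V$ by a similarity $x\mapsto y$ of ratio $1/\ell$ which turns $e_z$ into $e$. Let $V_k$ be the set of points of $V$ at distance at least $k\ell$ from $\partial V$. We keep the rods contained in $V_3$. Let $\chi_V$ be a cut-off at scale $\ell$, supported in $V_1$ and equal to $1$ on $V_2$.
\end{itemize}
Such a configuration is obtained by putting rectangles in a row above the plane, in the order $1,2,3,4,\{5,6\},7,8,9$ towards the axis. The wall $W_5$ lies above $W_6$, which stays away from $W_4$. The wall $W_2$ has a foot which forms the gap with the plane. The walls $W_8$ and $W_9$ taper at a fixed angle to the sides of $V$, and $W_9$ is prolonged to the much smaller next level.

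We also enlarge $W_1$ and $W_4$ to \emph{hoods}. This means that, for some $r_*,z_*$, the wall contains
\[
\big([\de,r_*+1]\times[\de,z_*+1]\big)\setminus\big([0,r_*)\times[0,z_*)\big).
\]
The inner rectangle $[0,r_*)\times[0,z_*)$ contains the rest of this wall, its slug, and all later walls and levels. The earlier walls and slugs lie outside the outer rectangle $[0,r_*+1]\times[0,z_*+1]$. A hood has two \emph{openings} of width $\de$, one along the axis and one along the plane. Away from the gaps, valves and openings, the walls keep a fixed distance from each other, from the axis and from the plane. Their Lipschitz character is uniform in $m$.

We set $\rho_0=\rho_0^W+\rho_0^S+\rho_0^V$. The part $\rho_0^W$ equals $K=\de^{-10000}$ on the walls and rods, and $\rho_0^S$ is the density of the slugs. Both are cut off smoothly inside these sets, within distance $1/K$ of their boundaries. Finally $\rho^V_0=\de\chi_V^2\sigma_0(y_2)^2$. The transported parts are denoted by $\rho^W,\rho^S,\rho^V$.

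\medskip\noindent{\bf Test fields.}
When working at level $m$, we call $W_0$ the last wall of level $m-1$, and $W_{10},\dots,W_{13}$ the first four walls of level $m+1$. Walls which do not exist are ignored. Choose smooth stream functions $\chi_j$, equal to $1$ on $W_j$ and to $0$ on the other walls and near the axis, with the following properties.
\begin{itemize}
\item Across a gap of $W_j$, $\chi_j$ is the Poiseuille cubic, slightly compressed so as to be constant within distance $s$ of the walls.
\item Across a slug of $W_j$ it is affine in $z$, except within distance $2s$ of the walls.
\item Near $V$ we have $\chi_8+\chi_9=1$, and $\partial_r\chi_8=1/d$, $\partial_z\chi_8=0$ on $V_1$.
\item It vanishes near the other slugs, gaps and valves. Away from the valves, it is constant within distance $s$ of each wall.
\end{itemize}
Put $\phi_j=\na^*\chi_j$ and $\phi[\xi]=\sum\xi_j\phi_j$. Beyond the ends of a gap or valve we let the transition layer widen linearly. Then $|\phi_j|\le C$ near the slugs, and
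\begin{equation}\label{phi}
|\na\phi_j|\le C/\ve,\qquad |\na\phi_j|\le Cs^{-2}\text{ away from the valves},\qquad \nu\int_{\text{outside the gaps}}|\na\phi_j|^2\le C\de .
\end{equation}
Indeed, the ends of gaps, the ends and sides of valves, the sides of slugs and the openings contribute respectively $\nu h^{-2}$, $\nu d^{-2}$, $\nu/(\de d\ell)$, $\nu/s$ and $\nu\de^{-4}$. We fix $\Pi_{n_0}\in\cI$ and take
\[
u_0=\mu^{-1}\Pi_{n_0}\phi_1\quad\text{in $n_0$-units}.
\]

To a hood $H$ we associate the cut-off $\zeta_H=1-(1-\zeta')(1-\zeta'')$. Here $\zeta''$ is a fixed product cut-off between the inner and outer rectangles. The function $\zeta'$ equals $1$ within distance $s$ of $H$, vanishes at distance $\de^{19/2}$, and satisfies
\[
|\na^k\zeta'|\le C|\log\de|^{-1}\dist(\cdot,H)^{-k},\qquad k=1,2 .
\]
Let $\zeta_m$ be the cut-off of the first hood of level $m$ if $m>n_0$, and $\zeta_m=1$ if $m\le n_0$.

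\medskip\noindent{\bf The force and the bootstrap assumptions.}
In the rest of this section only the levels $m\le N$ are present, and $\zeta_{N+1}=0$. Let $\Psi_j(t)$ be the mean of $\psi$ over $W_j$. In $m$-units put
\[
Y_m(t)=\int_0^t(\Psi_8-\Psi_9)\,dt',\qquad n_0\le m<N .
\]
This measures the volume which has passed through the valve. Let $t_{m+1}$ be the first time at which $|Y_m|=1$, and let $t_k=0$ for $k\le n_0$. In the original variables we take
\begin{equation}\label{force}
f=-\sum_m\frac{\de_m}{T_m}\,1_{\{t<t_{m-J_m}\}}\na^*\big((\zeta_m-\zeta_{m+1})\psi\big),\qquad J_m=\Big\lfloor\frac{\log\de_m}{\log\theta}\Big\rfloor .
\end{equation}
Lemma \ref{local}, applied between the switching times, gives a maximal strong solution. Let $\gamma\ge0$ be the function such that $f=-\na^*(\gamma\psi)$. In $m$-units define
\[
\cN_m(t)=\sup_{[0,t]}\int\zeta_m\rho|u|^2+\int_0^t\!\!\int\zeta_m\big(\nu|\na u|^2+\gamma\rho|u|^2\big),\qquad
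\alpha_m(t)=\sup_{t'\le t}\,(1+t-t')^4\cN_m(t')^{1/2}.
\]
Note that $\alpha_{m+1}\le C_*\alpha_m$ and $\alpha_{n_0-1}\le\alpha_{n_0}$. We assume that the solution exists on $[0,\bar t\,]$, with $\bar t\le t_N$, and that on this interval
\begin{itemize}
\item[(B1)] $\alpha_m\le B$ for $n_0\le m\le N$;
\item[(B2)] in $m$-units, particles starting within distance $\de/4$ of level $m$ move by at most $\de^{21/2}$;
\item[(B3)] $\|\na f\|_{L^2(0,\bar t;L^2)}\le1$ in the original variables;
\item[(B4)] $\min\{\bar t,t_{m+1}\}\le t_m+(\tau_0+1)T_m$ whenever $n_0\le m<N$ and $t_m\le\bar t$.
\end{itemize}
By (B2), every hood cut-off is locally equal to $0$ or $1$ on the support of $\rho$, and is constant along the trajectories there. In particular $\rho f=-\gamma\rho u$. By (B4),
\begin{equation}\label{rest}
\bar t-t_k\le C_\mu T_k\qquad\text{whenever }t_k\le\bar t .
\end{equation}

\subsection{Lower order estimates}

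Fix $m$ and use $m$-units. Write $\alpha=\alpha_{m-1}(\bar t)$ and $\varpi(t)=1+\bar t-t$. Let $\Om_m$ be the cylinder generated by the inner rectangle of the first hood of level $m-1$. For $m=n_0$ we use the cylinder of the same size. By symmetry, $u$ has mean zero on $\Om_m$. Set
\[
\Lambda(t)^2=\nu\int_{\Om_m}|\na u|^2+\de\int_{\text{levels }m-1,\,m,\,m+1}\rho|u|^2 .
\]
On these three levels $\gamma\ge\de/C_*$ until the damping is switched off. By \eqref{rest}, the time remaining after that is at most $C_*/\de$. Hence
\begin{equation}\label{Lam}
\int_0^t\Lambda^2\le C_*\alpha^2\varpi(t)^{-8},\qquad \int_0^{\bar t}\big(\Lambda+\|\sqrt{\zeta_{m-1}\rho}\,u\|_{L^2}\big)\le C_*\alpha .
\end{equation}
The second bound follows by splitting time into unit intervals. We shall use this splitting repeatedly.

We call $w=\na^*\psi_w$ \emph{adapted}, with values $\sw_j$ and size $\Lambda_w$, if
\[
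\nu\int_{\Om_m}|\na w|^2+\de\int_{\text{levels }m,\,m+1}\rho^S|w|^2\le\Lambda_w^2
\]
and, for $0\le j\le13$,
\begin{equation}\label{adapt}
\|w\|_{L^2(W_j)}+\|w\|_{L^2(\partial W_j)}+\|\psi_w-\sw_j\|_{L^\infty(W_j)}\le\de^{100}\Lambda_w .
\end{equation}

\begin{lemma}\label{geom}
The displacements in {\rm(B2)} are at most $C\sqrt m\,\de^{11}$. The field $u(t)$ is adapted with values $\Psi_j(t)$ and size $\Lambda(t)$. Its $L^2$ norms on the rods of $V$ and on their boundaries are at most $\de^{100}\Lambda$.
\end{lemma}

\begin{proof}
In the original variables the right side of \eqref{h1} is at most
\[
\frac c2\|\na^2u\|_{L^2}^2+C\big(1+\|\na u\|_{L^2}^6+\|\na f\|_{L^2}^2\big).
\]
As in \cite{FGT}, divide by $(1+\|\na u\|_{L^2}^2)^2$ and use (B1), (B3) and H\"older's inequality. This gives $\int_0^{\bar t}[u]^{2/3}dt\le C$.

In $m$-units, Jensen's inequality then gives $\int_I\log(2+[u])\,dt\le Cm$ on each interval $I$ of length at most one. Apply Lemma \ref{bg} with $k=Cm+\log_2(2+[u])$. At the points concerned we have $r\ge\de/2$. By \eqref{Lam}, the displacement is at most
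\[
C\ve\,\de^{-1/2}\nu^{-1/2}\sqrt m=C\sqrt m\,\de^{11}.
\]

Let $W$ be a wall or the union of the rods, and let $X$ be the flow. By \eqref{Lam} and Minkowski's inequality, $\int_W\rho_0^W|X(t,x)-x|^2\le C$. So the particles of density $K$ which move by more than $K^{-1/3}$ have measure at most $CK^{-1/3}$. Since $X$ preserves volume, $|W\setminus\{\rho^W=K\}|\le CK^{-1/3}$. Therefore
\[
\|u\|_{L^2(W)}\le CK^{-1/2}\de^{-1/2}\Lambda+CK^{-1/9}\|u\|_{L^6(\Om_m)}\le\de^{1000}\Lambda .
\]
Interpolation with the $H^1$ norm bounds the trace of $u$ and $\|u\|_{L^3(W)}$ by $\de^{400}\Lambda$. Morrey's inequality in the meridian plane then bounds the oscillation of $\psi$ on a wall.
\end{proof}

\begin{lemma}\label{elem}
Let $w$ be adapted.

{\rm(i)} For a gap or slug between $W_i$ and $W_j$ with coefficient $c$ we have, respectively,
\[
\nu\int_{\rm gap}\na\phi[\xi]:\na w\quad\text{or}\quad\int\rho^S_{\rm slug}\,\phi[\xi]\cdot w\ =\ c(\xi_i-\xi_j)(\sw_i-\sw_j)+o(1)|\xi|\Lambda_w .
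\]

{\rm(ii)} For a gap, $\sqrt c\,|\sw_i-\sw_j|\le\sqrt\nu\|\na w\|_{L^2({\rm gap})}+o(1)\Lambda_w$. Thus $|\sw_j|\le C_*\Lambda_w$ for every wall joined to the plane by a chain of gaps.

{\rm(iii)} Let $W_j$ be a hood with cut-off $\zeta$, and let $c$ be the resistance between $W_{j-1}$ and $W_j$. The field
\[
\mathcal C_jw=\na^*\big(\zeta(\psi_w-\sw_j\chi_j)\big)+\sw_j\phi_j
\]
is adapted with size $C\Lambda_w$, satisfies $\rho\,\mathcal C_jw=\zeta\rho w$, and
\[
\nu\int\na w:\na\mathcal C_jw=\nu\int\zeta|\na w|^2+c(\sw_j-\sw_{j-1})\sw_j+o(1)\Lambda_w^2 .
\]
\end{lemma}

\begin{proof}
(i) Consider a vertical gap at radius $r_0$. Up to an error $o(1)|\xi|\Lambda_w$, we may use the exact cubic $\chi$, keep only the derivative $\partial_r\phi_z$, and freeze $r$ at $r_0$. We have $\chi'''=-12h^{-3}$. One integration by parts across the gap and \eqref{adapt} give the claim. The horizontal gap is treated in the same way, with $\chi=\frac32z/h-\frac12(z/h)^3$.

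For a slug with its nominal density and an exactly affine profile, the identity follows by integrating $\partial_z\psi_w$. By (B2), the difference is supported in the $2s$-neighborhood $E$ of its boundary. There
\[
\|w\|_{L^1(E)}\le C\sqrt s\,\big(\|\sqrt{\rho^S_{\rm slug}}\,w\|_{L^2}+s\|\na w\|_{L^2(\Om_m)}\big)\le C\de\Lambda_w .
\]

(ii) This follows from (i) and the Cauchy--Schwarz inequality.

(iii) Put $w'=w-\sw_j\phi_j=\na^*\psi'$. This field is adapted, with value $0$ on $W_j$. We have
\begin{equation}\label{comm}
|\na\na^*(\zeta\psi')-\zeta\na w'|\le C|\na\zeta|\big(|w'|+r^{-2}|\psi'|\big)+C|\na^2\zeta|\,r^{-1}|\psi'| .
\end{equation}
Write $\mathsf d=\dist(\cdot,W_j)$. On $\{s\le\mathsf d\le\de^{19/2}\}$, Hardy's inequality and \eqref{adapt} bound $w'/\mathsf d$ and $\psi'/(r\mathsf d^2)$ in $L^2$ by $C\nu^{-1/2}\Lambda_w$. The derivatives of $\zeta''$ matter only in the openings. There the Poincar\'e and Hardy inequalities bound $w'$ and $r^{-2}\psi'$ in $L^2$ by $C\de\nu^{-1/2}\Lambda_w$. Hence
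\[
\sqrt\nu\,\|\na\mathcal C_jw-\zeta\na w-(1-\zeta)\sw_j\na\phi_j\|_{L^2}\le C|\log\de|^{-1}\Lambda_w .
\]
By \eqref{phi}, $\sqrt\nu(1-\zeta)\na\phi_j$ differs by $o(1)$ in $L^2$ from the restriction of $\sqrt\nu\na\phi_j$ to the gap between $W_{j-1}$ and $W_j$. Now apply (i).
\end{proof}

Let $\cP=R_*(\Psi_9-\Psi_{10})$ be the pressure drop in the gate. Let $\cP^-$ be the pressure drop in the preceding gate, in $m$-units. They are zero if the gate is absent. Define
\[
p_j=\int\rho u\cdot\phi_j\quad(1\le j\le7),\qquad p_8=\int\rho u\cdot(\phi_8+\phi_9).
\]

\begin{lemma}\label{ode}
With $\Psi=(\Psi_1,\dots,\Psi_8)$ we have $|p|\le C_\mu\cN_m^{1/2}$ and
\begin{equation}\label{pe}
p=\mathsf M\Psi+o(1)\Lambda,\qquad \dot p=-\mathsf R\Psi+\cP^-\mathsf e_1-\cP\,\mathsf e_8+o(1)\Lambda .
\end{equation}
If $m>n_0$, then
\begin{equation}\label{en}
\cN_m(t)\le3\sup_{t'\le t}\Big|\int_0^{t'}\cP^-p_1\Big|+o(1)\alpha^2\varpi(t)^{-8}.
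\end{equation}
\end{lemma}

\begin{proof}
The fields defining $p$ vanish on the supports of $\rho^W$ and $\rho^V$. Test \eqref{sc} by them. The convective term has the factor $\ve s^{-2}=\de^5$, and the damping term is at most $C\sqrt\de\Lambda$. Then \eqref{phi} and Lemma \ref{elem}(i) give \eqref{pe}. Testing \eqref{sc} by $\mathcal C_1u$ gives
\[
\frac12\frac d{dt}\int\zeta_m\rho|u|^2+\int\zeta_m(\nu|\na u|^2+\gamma\rho|u|^2)=\cP^-\Psi_1+o(1)\Lambda^2 .
\]
Since $\Psi_1=p_1/\mu+o(1)\Lambda$ and $|\cP^-|\le C_*\Lambda$, \eqref{en} follows from \eqref{Lam}.
\end{proof}

\subsection{The estimates for the valve}

Let $m<N$. We compare the flow with an ideal circuit on the walls $W_1,\dots,W_{12}$, in which the valve is replaced by the periodic cell. Let $\mathbf M$ and $\mathbf R$ be the bilinear forms obtained by summing $c(\xi_i-\xi_j)(\xi_i'-\xi_j')$ over the slugs and the gaps of these walls. Their coefficients do not depend on $m$. We denote the mean over $\mathbb T$ by $\langle\cdot\rangle$.

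The functions $\hP_0=\Psi_0$ and $\hP_{13}=\Psi_{13}$ are given. The unknowns are $\hP_1,\dots,\hP_{12}$, a function $\sigma$ on $\mathbb T$, and a solenoidal field $v$ on $\mathbb T$ which vanishes on the rods and has mean $(\hP_8-\hP_9)e$. With $\dot v=v_t+Av\cdot\na v$, the equations are
\begin{equation}\label{cell}
\sigma_t+Av\cdot\na\sigma=0,\qquad \mathbf M(\partial_t\hP,\xi)+\mathbf R(\hP,\xi)+\langle\sigma^2\dot v\cdot\phi+\nu_0\na v:\na\phi\rangle=0 .
\end{equation}
Here $\xi_0=\xi_{13}=0$, and $\phi$ is any solenoidal $H^1$ field which vanishes on the rods and has mean $(\xi_8-\xi_9)e$. Initially $\sigma=\sigma_0$ and the other unknowns vanish, except that $\hP_1(0)=\Pi_{n_0}/\mu$ if $m=n_0$. Put
\[
\hat\cP=R_*(\hP_9-\hP_{10}),\qquad \hat Y=\int_0^t(\hP_8-\hP_9).
\]
By \eqref{cell}, there are a periodic pressure $q$ of mean zero and a vector $\mathbf G(t)$ such that
\begin{equation}\label{cellp}
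\sigma^2\dot v-\nu_0\Delta v+\na q=\mathbf G\quad\text{outside the rods},\qquad \mathbf G\cdot e=\hat\cP .
\end{equation}

For $|Y|\le2$, let $O_Y$ be the translated slot $(Y-1-2\ka,Y-1-\ka)$ with the points $j\ka^4$, $j\ge0$, removed. Summing over its components $I$, put
\[
R(Y)=\frac{96\nu_0}{\sum|I|^3},\qquad\Phi(Y)=\int_0^YR .
\]
The function $R$ is continuous and positive, and
\begin{equation}\label{RY}
R=\ka^2\ \text{ for }Y\le1+\ka,\qquad R\ge\ka^{-4}\ \text{ for }Y\ge1+2\ka .
\end{equation}
The next two lemmas are proved in Appendix \ref{app}.

\begin{lemma}\label{creg}
System \eqref{cell} has a solution on $[0,\bar t\,]$ with $\|\sigma\|_{W^{1,\infty}}+\|v\|_{W^{1,\infty}}+\sum_{j=1}^{12}|\hP_j|\le C$. Moreover $\int_0^tb^2\le C\alpha^2\varpi(t)^{-8}$, where
\[
b=\sum_{j=1}^{12}\big(|\hP_j|+|\partial_t\hP_j|\big)+\|v\|_{W^{1,\infty}}+\|v_t\|_{W^{1,\infty}}+\|q\|_{L^\infty}+|\mathbf G| .
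\]
\end{lemma}

\begin{lemma}\label{claw}
Let $a$ be small. As long as $|\hat Y|\le1+\ka$, every $\vartheta\in H^1(0,t)$ with $\vartheta(0)=0$ satisfies
\begin{equation}\label{open}
\Big|\int_0^t\hat\cP\vartheta\Big|\le C_*\ka\,\alpha\,\varpi(t)^{-4}\|\vartheta\|_{H^1(0,t)} .
\end{equation}
As long as $|\hat Y|\le2$, we have $|\int_0^t\hat\cP-\Phi(\hat Y(t))|\le\ka/2$.
\end{lemma}

We now transfer these properties to the true flow.

\begin{lemma}\label{valve}
For $t\le\min\{\bar t,t_{m+1}\}$, \eqref{open} holds with $\cP$ in place of $\hat\cP$. As long as $|Y_m|\le3/2$,
\begin{equation}\label{law}
\Big|\int_0^t\cP-\Phi(Y_m(t))\Big|\le\ka .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{claw} it suffices to prove
\begin{equation}\label{close}
\|\Psi_j-\hP_j\|_{L^2(0,t)}\le o(1)\,\alpha\,\varpi(t)^{-4},\qquad1\le j\le12,
\end{equation}
since this also gives $Y_m-\hat Y=o(1)$.

{\it Step 1. The comparison field.}
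Let $\psi_v$ be the periodic stream function of $v-\langle v\rangle$ with mean zero. Set
\[
U=\phi[\hP]+\na^*\big(\ell d^{-1}\chi_V\psi_v(y)\big),\qquad \Sigma=\sqrt\de\,\chi_V\sigma(y),\qquad w=u-U .
\]
Thus $rU=d^{-1}v(y)$ on $V_2$, after rotation, and $U$ vanishes on the walls and on the rods of $V$. The field $w$ is adapted, with values $\sw=\Psi-\hP$ and size $\Lambda_*=C(\Lambda+b)$.

Put $\zeta=\zeta_m-\zeta_{W_{13}}$ and $\tilde w=\mathcal C_1w-\mathcal C_{13}w$, where $\mathcal C_1$ is the identity if $m=n_0$. Let
\[
\cH=\int\zeta\rho|w|^2,\qquad\cD=\nu\int\zeta|\na w|^2,\qquad \dot U=U_t+\ve U\cdot\na U .
\]
The terms of $U$ containing $\hP_0$ and $\hP_{13}$ vanish on the support of $\zeta\rho$, so they are never differentiated in time. Test \eqref{sc} by $\tilde w$. Since $\sw_0=\sw_{13}=0$, Lemma \ref{elem}(iii) gives
\begin{equation}\label{rel}
\frac12\dot\cH+\cD\le-\int\zeta\rho\,\dot U\cdot w-\nu\int\na U:\na\tilde w+Cb\cH+\int\gamma\zeta\rho|U|^2+o(1)\Lambda_*^2 .
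\end{equation}
Here we used that $\ve|\na U|\le Cb$ on the support of $\zeta\rho$. Every point of $V$ is within distance $C\ell$ of a rod. So Poincar\'e's inequality and Lemma \ref{geom} give
\begin{equation}\label{poin}
\sqrt\de\,\|w\|_{L^2(V)}\le C\cD^{1/2}+o(1)\Lambda_*,\qquad \sqrt\de\,\|w\|_{L^2(V)}\le C\Lambda_* .
\end{equation}

{\it Step 2. The densities.}
Let $\mathsf d$ be the distance to the union of $W_1,\dots,W_{12}$ and the rods of $V$. Put
\[
\Delta_W=\ve^{-1}\Big(\int\zeta\rho^W\mathsf d^2\Big)^{1/2},\qquad \Delta_V=d^{-1}\big\|\sqrt{\zeta\rho^V}-\Sigma\big\|_{L^2}.
\]
Both vanish at $t=0$, and so does $\cH$. On the support of $\zeta\rho$ we have $|U|+|\dot U|\le Cb\min\{\mathsf d/\ve,1/d\}$. Hence
\[
\dot\Delta_W\le\|\sqrt{\zeta\rho^W}u\|_{L^2}\le\cH^{1/2}+Cb\Delta_W .
\]
The first inequality and \eqref{Lam} show that $\Delta_W\le C$. So the damping term in \eqref{rel} is at most $C\de b^2$.

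The residual $\Sigma_t+\ve U\cdot\na\Sigma$ is $O(\sqrt\de\,d\,b)$ on $V_2$. It is $O(\sqrt\de\,b)$ on $V\setminus V_2$, a set of measure $O(d^2)$. Also $\ve|\na\Sigma|\le C\sqrt\de\,d$. Thus
\[
\dot\Delta_V\le C\sqrt\de\,\big(\|w\|_{L^2(V)}+b\big).
\]
Since $\int b\le C$, the sum $\Delta=\Delta_W+\Delta_V$ satisfies
\begin{equation}\label{Del}
\Delta(t)\le C\int_0^t\big(\cH^{1/2}+\cD^{1/2}+o(1)\Lambda_*\big).
\end{equation}
Factoring $\zeta\rho^V-\Sigma^2$ as a difference of squares, we also get
\begin{equation}\label{den}
\Big|\int(\zeta\rho^W+\zeta\rho^V-\Sigma^2)\,\dot U\cdot w\Big|\le Cb\Delta\big(\cH^{1/2}+\sqrt\de\|w\|_{L^2(V)}\big).
\end{equation}

{\it Step 3. The residual.}
We claim that
\begin{equation}\label{res}
\int_V\Sigma^2\dot U\cdot w+\nu\na U:\na w=\hat\cP\,(\sw_8-\sw_9)+o(1)\Lambda_*^2 .
\end{equation}
On $V$ we have $\Sigma^2|\dot U|\le C\de b/d$ and $\sqrt\nu|\na U|\le C\sqrt\de\,b/d$. By \eqref{poin}, a subset of $V$ of measure $O(d^2)=O(\de|V|)$ therefore contributes $O(\sqrt\de)\Lambda_*^2$. The curvature terms, which come from $r=1+O(d)$, are smaller still.

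Let $\chi'$ be a cut-off supported in $V_4$ and equal to $1$ on $V_5$. Multiply \eqref{cellp} by $\de d^{-1}\chi'rw$ and integrate in $dr\,dz$, noting that $rw$ is solenoidal in the meridian plane. The boundary terms on the rods are negligible by Lemma \ref{geom}. The terms containing $\na\chi'$ are bounded by $C\de d^{-1}b|w|$ on $V\setminus V_5$. So the left side of \eqref{res} equals
\[
\de d^{-1}\int_V\mathbf G\cdot w+o(1)\Lambda_*^2 .
\]
The vertical component of $\mathbf G$ is $\hat\cP$. Integrating $\partial_r\psi_w$ across $V$ gives $\hat\cP(\sw_8-\sw_9)$. For the horizontal component, insert a cut-off in $z$ which varies over a length $d$ at the two ends of $V$, and integrate $\partial_z(\psi_w-\sw_9)$ by parts. What remains is controlled by $C\de d^{-1}b\int|w|$ over the two end squares, which again have measure $O(d^2)$. This proves \eqref{res}.

By \eqref{phi} and Lemma \ref{elem}(i), the slugs and the viscous term outside $V$ contribute
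\[
\mathbf M(\partial_t\hP,\sw)+\mathbf R(\hP,\sw)+o(1)\Lambda_*^2 .
\]
By \eqref{cell} and \eqref{cellp}, $\mathbf M(\partial_t\hP,\sw)+\mathbf R(\hP,\sw)+\hat\cP(\sw_8-\sw_9)=0$.

{\it Step 4. Gronwall's inequality.}
From \eqref{rel}, \eqref{poin}, \eqref{den} and Step 3,
\[
\dot\cH+\cD\le Cb\cH+Cb\Delta\cH^{1/2}+Cb^2\Delta^2+o(1)\Lambda_*^2 .
\]
Let $\Gamma(t)=\sup_{t'\le t}\varpi(t')^8\big(\cH(t')+\int_0^{t'}\cD\big)$. By \eqref{Del}, $\Delta\le C\varpi^{-3}(\Gamma^{1/2}+o(1)\alpha)$. As $\varpi$ is decreasing,
\[
\Gamma(t)\le o(1)\alpha^2+C\int_0^t(b\varpi+b^2\varpi^2)\,\Gamma .
\]
Lemma \ref{creg} gives $\int(b\varpi+b^2\varpi^2)\le C$, so $\Gamma\le o(1)\alpha^2$. Each of $W_1,\dots,W_{12}$ is joined to the plane by gaps on which $\zeta=1$. Hence \eqref{close} follows from Lemma \ref{elem}(ii).
\end{proof}

\subsection{The cascade}

An open valve shields the levels behind it.

\begin{lemma}\label{att}
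If $n_0\le m<N$ and $t\le\min\{\bar t,t_{m+1}\}$, then $\alpha_{m+1}(t)\le\ka^{1/3}\alpha_{m-1}(t)$. The times $t_m$, $m\ge n_0$, which lie in $[0,\bar t\,]$ occur in increasing order.
\end{lemma}

\begin{proof}
We may take $\bar t=t$. Let $\vartheta$ be the momentum $p_1$ of level $m+1$. By \eqref{pe} and \eqref{Lam}, $\|\vartheta\|_{H^1(0,t')}\le C_*\alpha\varpi(t')^{-4}$. Then \eqref{en} at level $m+1$ and Lemma \ref{valve} give
\[
\cN_{m+1}(t')\le(C_*\ka+o(1))\alpha^2\varpi(t')^{-8}.
\]
The change of time unit costs a factor $\theta^{-8}$. The first claim follows for small $\ka$.

If $m>n_0$ and $t\le t_m$, Lemma \ref{elem}(ii) now gives
\begin{equation}\label{quiet}
|p(t)|+|Y_m(t)|\le C_*\alpha_m(t)+o(1)\le C_*\ka^{1/3}+o(1)\le\omega .
\end{equation}
Thus $t_{m+1}>t_m$.
\end{proof}

\begin{lemma}\label{boot}
Assumptions {\rm(B1)--(B4)} hold with strict inequalities. The $m$-th term of \eqref{force} has norm at most $C2^{-m}$ in $L^2(0,\bar t;H^1)$. If $t_{m+1}\le\bar t$, then
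\begin{equation}\label{pass}
T_m/C_\mu\le t_{m+1}-t_m\le C_\mu T_m,\qquad Y_m(t_{m+1})-Y_m(t_m)\ge\tfrac12 .
\end{equation}
\end{lemma}

\begin{proof}
In $m$-units let $\pi_m=\int_0^t\cP^-$ for $m>n_0$, and $\pi_{n_0}\equiv\Pi_{n_0}$. The scaling gives
\[
\pi\triangleq\int_0^t\cP=g\,\pi_{m+1}.
\]
By \eqref{law} and \eqref{RY}, $|\pi|\le2\ka$ for $t\le t_{m+1}$. We prove by induction that, if $t_m\le\bar t$, there is $\Pi_m\in\cI$ such that
\begin{equation}\label{ind}
|\pi_m|\le2\max\cI\ \text{ on }[0,\bar t\,],\qquad|\pi_m-\Pi_m|\le\omega\ \text{ on }[t_m+\omega,\bar t\,].
\end{equation}
This is clear for $m=n_0$. Assume it for some $m<N$.

{\it Step 1. The open valve.}
Consider $t_m\le t\le\min\{\bar t,t_{m+1}\}$, an interval of length at most $\tau_0+1$. By \eqref{pe},
\[
\dot p=-\mathsf R\mathsf M^{-1}p+\dot\pi_m\mathsf e_1-\dot\pi\,\mathsf e_8+o(1)\Lambda .
\]
The value at $t_m$ is bounded by \eqref{quiet} if $m>n_0$, and is $\Pi_{n_0}\mathsf e_1+o(1)$ if $m=n_0$. Integrating by parts in Duhamel's formula, we get
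\[
|p_8(t)-\Pi_mG(t-t_m)|\le C_\mu\omega .
\]
Next, $\dot Y_m=\Psi_8-\Psi_{10}-\cP/R_*$. By Lemmas \ref{elem}(ii) and \ref{att}, $\int_0^t|\Psi_{10}|\le C_*\alpha_{m+1}(t)+o(1)\le\omega$. Hence
\[
|Y_m(t)-\Pi_mF(t-t_m)|\le C_\mu\omega .
\]
For small $\omega$, Lemma \ref{net} now gives (B4) with strict inequality. If $t_{m+1}\le\bar t$, it also gives $Y_m(t_{m+1})=1$ and $|t_{m+1}-t_m-\tau(\Pi_m)|\le C_\mu\omega$. So \eqref{pass} holds, and
\[
\Pi_{m+1}\triangleq p_8(t_{m+1})/g\in\cI .
\]

{\it Step 2. The valve closes.}
By \eqref{rest}, the interval $[t_{m+1},\bar t\,]$ has length at most $C_\mu\theta$. We argue as long as $Y_m\ge0$ and $|\pi|\le2g\max\cI$. By \eqref{law} and \eqref{RY}, either $Y_m\le1$ and $|\pi|\le2\ka$, or $1\le Y_m\le1+3\ka$ and $\pi\ge-\ka$. In both cases the function $Z=R_*(Y_m-1)+\pi$ satisfies
\[
|\pi-Z_+|\le C_*\ka,\qquad\dot Z=R_*(\Psi_8-\Psi_{10}).
\]
By \eqref{pe}, Lemma \ref{elem}(ii) and (B1),
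\[
|p_8-g\Pi_{m+1}+\pi|\le C_\mu B\sqrt\theta+3\ka .
\]
By Lemma \ref{ode} at level $m+1$, $|\Psi_{10}|\le C_\mu B\eta$, up to a term which is $o(1)$ in $L^1$. Our choice of $\eta,\theta,\ka$ therefore gives
\[
\dot Z=R_*\mu^{-7}(g\Pi_{m+1}-Z_++E_1)+E_2,\qquad|E_1|\le\omega/4,\qquad\int|E_2|=o(1),
\]
with $|Z(t_{m+1})|\le2\ka$. Since $\omega<\min\cI$, we have $Z\ge-3\ka$. Solving the equation, we find
\[
\big|\pi(t)-g\Pi_{m+1}\big(1-e^{-R_*\mu^{-7}(t-t_{m+1})}\big)\big|\le\omega/2,\qquad Y_m\ge1-C_*\ka .
\]
So the two provisional conditions persist up to $\bar t$. We take $R_*$ so large that $g\max\cI\,e^{-R_*\mu^{-7}\omega\theta}\le\omega/2$. This proves \eqref{ind} for $m+1$.

{\it Step 3. The energy.}
For $m=n_0$ the energy inequality gives $\alpha_m\le C_\mu$. Let $m>n_0$. For $t\le t_m$, Lemma \ref{att} gives $\alpha_m(t)\le1$. For $t\ge t_m$, write $p_1=\pi_m-E$. By \eqref{pe}, $\dot E=\mu(\Psi_1-\Psi_2)+o(1)\Lambda$, so that $\int_0^t|\dot E|\le C_\mu\alpha_m(t)+1$. Moreover,
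\[
\int_0^t\cP^-p_1=\frac12\pi_m^2-\pi_mE+\int_0^t\pi_m\dot E .
\]
Thus \eqref{en} and \eqref{ind} give $\cN_m(t)\le C_\mu(1+\alpha_m(t))$. By \eqref{rest},
\[
\alpha_m(t)\le C_\mu\big(\alpha_m(t_m)+\cN_m(t)^{1/2}\big).
\]
Hence $\alpha_m\le C_\mu$. We take $B$ to be twice this constant, which improves (B1).

{\it Step 4. The force.}
For $t\le t_k$ and $m>k$, iteration of Lemma \ref{att} gives
\begin{equation}\label{deep}
\alpha_{m-1}(t)\le B\ka^{(m-k-1)/6}.
\end{equation}
By \eqref{comm}, Hardy's inequality and scaling, the $m$-th term of \eqref{force} has norm at most $CC_*^m\ka^{J_m/6}$ in $L^2_tH^1_x$. Since $J_m\ge m/C_*-1$, this is at most $C2^{-m}$ for small $\ka$. This improves (B3). Lemma \ref{geom} improves (B2).
\end{proof}

\section{Proof of the main results}\label{s4}

\subsection{Proof of Theorem \ref{tm1}}

{\it Step 1. Solutions with finitely many levels.}
Let $(\rho^N,u^N,f^N)$ be the solution of Section \ref{s3}, with times $t_n^N$. Assumptions (B1)--(B4) hold for small $\bar t$. By Lemma \ref{boot} and continuity, they hold as long as the solution exists and $\bar t\le t_N^N$.

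By (B2), the mass of level $m$ stays in $\{r\ge\de_mL_m/2\}$. So, in the original variables, Lemma \ref{bg} gives the hypothesis of Lemma \ref{cont} with
\[
\mathfrak a=C\sum_m(\de_mL_m)^{-1}\|\na u^N\|_{L^2(\Om_m)}^2 .
\]
By (B1) and \eqref{deep}, for small $\ka$ the integral of $\mathfrak a$ up to time $t_n^N$ is at most
\[
C\sum_mC_*^m\min\{1,\ka^{(m-n-1)/3}\}\le C(n).
\]
Thus the solution exists up to $t_N^N$. For each fixed $n$, the norms in the definition of a strong solution are bounded on $[0,t_n^N]$, uniformly in $N$.

{\it Step 2. The limit $N\to\infty$.}
Along a subsequence, $t_n^N\to t_n$ for every $n$. By \eqref{pass}, $t_n$ increases strictly to a finite time $T$. The bounds of Step 1 and the standard compactness theory \cite[Chapter 2]{L} give a limit $(\rho,u)$, which is a strong solution on $[0,T)$ with data $(\rho_0,u_0)$.

The terms of \eqref{force} are linear in $u^N$ and uniformly summable. So the limit force is again given by \eqref{force}, and $\|f\|_{L^2(0,\infty;H^1)}\le C2^{-n_0}\le\beta$. The bound on the support of the density given by (B2) passes to the limit, and so $\rho f=-\gamma\rho u$. The bounds \eqref{pass} also pass to the limit, since $Y_m$ is linear in $u$.

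{\it Step 3. The density and the blow-up.}
Recall that $L_m=(g^{25/2}\eta\theta)^{m/3}$. On level $m$,
\[
\rho\le C(g^{5001}/\eta)^mL_m,\qquad|\na\rho_0|\le C(g^{10001}/\eta)^m,\qquad r\ge\de_mL_m/2 .
\]
This level has volume at most $CL_m^3$. The constants $g$ and $\eta$ were fixed before $\theta$. For small $\theta$ and large $n_0$ we therefore have $\rho_0\in W^{1,1/\beta}$ and $\rho\le\min\{1,r^{1-\beta}\}$, and the data are supported in $\Om\cap\{|x|\le\beta\}$.

In $m$-units, $|\Psi_8-\Psi_9|\le C\|\na u\|_{L^2}$. So \eqref{pass} gives $\int_{t_m}^{t_{m+1}}\|\na u\|_{L^2}\,dt\ge c$. We return to the original variables and use H\"older's inequality. This yields
\[
\int_{t_m}^{t_{m+1}}\|\na u\|_{L^2}^{2+\beta}\,dt\ge c\,T_m\Big(\frac{\ve^2L_m^3}{T_m^2}\Big)^{1+\beta/2}=c\Big((g^{-25/2}\eta)^{1+\beta/2}\,\theta^{-\beta/2}\Big)^m .
\]
For small $\theta$ the right side tends to infinity. This proves \eqref{blow}. By uniqueness, $T$ is the lifespan of the strong solution. \hfill$\Box$

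\subsection{Proof of Theorem \ref{tm2}}

Suppose that $\rho\le Cr$ on $[0,T)$. Since also $\rho\le1$, Lemma \ref{bg} gives
\[
\|\sqrt\rho u\|_{L^\infty}^2\le Ck\|\na u\|_{L^2}^2+C4^{-k}[u]^2 .
\]
The function $\|\na u\|_{L^2}^2$ is integrable by the energy inequality. By Lemma \ref{cont} it is bounded, which contradicts Lemma \ref{local}. \hfill$\Box$

\appendix
\section{Technical lemmas on the cell problem}\label{app}

Here $\|\cdot\|$ is the $L^2$ norm for the normalized measure on $\mathbb T$. We put $\varrho=\sigma^2$ and $\mathfrak e(t)=\alpha\varpi(t)^{-4}$. The only information used about the data is
\[
|\hP_1(0)|+\|\hP_0\|_{L^2(0,t)}+\|\hP_{13}\|_{L^2(0,t)}\le C_*\mathfrak e(t),\qquad\alpha\le B .
\]
The form $\mathbf R$ is positive definite on $\{\xi_0=\xi_{13}=0\}$. Testing \eqref{cell} by the unknowns therefore gives
\begin{equation}\label{cen}
\mathbf M(\hP,\hP)+\|\sigma v\|^2+\int_0^t\big(|\hP|^2+\nu_0\|\na v\|^2\big)\le C_*\mathfrak e(t)^2 .
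\end{equation}
Since $v$ vanishes on the rods, $\|v\|\le C\|\na v\|$, uniformly in $a$.

\medskip\noindent{\bf Proof of Lemma \ref{creg}.}
With $\sigma_0$ replaced by $\sigma_0+\epsilon$, the problem is a nondegenerate planar Navier--Stokes system coupled to linear ODEs. It is solved locally by the usual iteration \cite{LS}. The estimates below do not depend on $\epsilon$. They give global existence and allow us to let $\epsilon\to0$. Norms of second derivatives are taken outside the rods.

{\it First estimate.}
Let $Z_1=\mathbf R(\hP^\circ,\hP^\circ)+\nu_0\|\na v\|^2$, where $\hP^\circ$ is $\hP$ with the two given entries replaced by $0$. Test by $(\partial_t\hP^\circ,v_t)$ and use the Stokes estimate. We get
\[
\dot Z_1+c\big(\mathbf M(\partial_t\hP,\partial_t\hP)+\|\sigma v_t\|^2+\|v\|_{H^2}^2\big)\le C(\hP_0^2+\hP_{13}^2)+C(1+\|v\|_{L^\infty}^2)Z_1 .
\]
As $\int Z_1\le C$, the Brezis--Gallouet inequality shows that $Z_1$ is bounded, exactly as in Lemma \ref{cont}. Then the last term is at most $\frac c2\|v\|_{H^2}^2+CZ_1$. So $Z_1$ and the time integral of the dissipation are at most $C\mathfrak e^2$.

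This controls $\partial_t\hP_j$ for $1\le j\le12$, $j\ne9$. The ODEs for $\hP_7$ and $\hP_{11}$ involve only these entries. Hence
\[
\|\hP_7\|_{H^2(0,t)}+\|\hP_{11}\|_{H^2(0,t)}\le C\mathfrak e(t).
\]
Both functions vanish at $t=0$, together with their first derivatives. From now on we use only test vectors supported in $\{8,9,10\}$, and regard $\hP_7,\hP_{11}$ as data. Let $m_8,m_{10}$ be the two masses involved.

{\it Second estimate.}
Differentiate in time, test by the first time derivatives, and integrate $\varrho_t=-A\dv(\varrho v)$ by parts. For $Z_2=m_8|\partial_t\hP_8|^2+m_{10}|\partial_t\hP_{10}|^2+\|\sigma v_t\|^2$ we obtain
\[
\dot Z_2+c\|v_t\|_{H^1}^2\le C\big(|\partial_t\hP_7|^2+|\partial_t\hP_{11}|^2\big)+C\|v\|_{H^2}^2(1+Z_2),\qquad Z_2(0)=0 .
\]
So $Z_2+\int_0^t\|v_t\|_{H^1}^2\le C\mathfrak e^2$. The Stokes estimate gives $\|v\|_{H^2}\le C$ and
\[
\int_0^t\big(\|v\|_{W^{2,4}}^2+\|q\|_{W^{1,4}}^2+|\mathbf G|^2\big)\le C\mathfrak e^2 .
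\]
By the decay of $\mathfrak e$, $\int_0^{\bar t}\|v\|_{W^{2,4}}\le C$. Thus $\sigma$ is bounded in $W^{1,\infty}(\mathbb T)$ and in $W^{2,4}$. In particular $|\varrho_t|\le C\sigma|v|$ and $\|\varrho_{tt}\|\le C$.

{\it Third estimate.}
Differentiate twice and test by the second time derivatives. By the preceding bounds, the nonlinear terms are at most
\[
C\|\na v_{tt}\|\big(\|v\|_{H^2}\|\sigma v_{tt}\|+\|v\|_{H^2}+\|v_t\|_{H^1}+\|v_t\|_{H^1}^2\big).
\]
Let $Z_3=m_8|\partial_t^2\hP_8|^2+m_{10}|\partial_t^2\hP_{10}|^2+\|\sigma v_{tt}\|^2+\|\na v_t\|^2$. Then $Z_3(0)=0$ and
\[
\dot Z_3+c\|v_{tt}\|_{H^1}^2\le C\big(|\partial_t^2\hP_7|^2+|\partial_t^2\hP_{11}|^2\big)+C\big(\|v\|_{H^2}^2+\|v_t\|_{H^1}^2\big)(1+Z_3).
\]
Hence $\int_0^t\|v_{tt}\|_{H^1}^2\le C\mathfrak e^2$. Apply the Stokes estimate to $v_t$, first in $L^2$ and then in $L^4$. This gives $\int_0^t\|v_t\|_{W^{2,4}}^2\le C\mathfrak e^2$. The constraint on $\langle v\rangle$ controls $\partial_t\hP_9$. This proves the bound on $b$. The uniform bounds on $v$ and $\hP$ follow by integrating the time derivatives of their squared norms. \hfill$\Box$

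\medskip\noindent{\bf Proof of Lemma \ref{claw}.}
In this proof the constants do not depend on $a$, and $o_a$ denotes quantities tending to $0$ with $a$. The only estimate used is \eqref{cen}. It implies
\[
\int_0^{\bar t}\big(\|\sigma v\|+\|\na v\|+\|\na v\|^2\big)\le C .
\]

The average of $v_2$ over $y_1$ does not depend on $y_2$. So $\|v_2-\langle v_2\rangle\|\le a\|\na v\|$. Also $A\langle v_2\rangle=\partial_t\hat Y$ and $Aa=a^{1/4}$. The transport equation therefore gives
\begin{equation}\label{shift}
\|\sigma-\sigma_0(y_2-\hat Y)\|\le CD^2a^{1/4}.
\end{equation}

Let $\varphi_Y\in H^1_0(O_Y)$ solve $-\nu_0\varphi_Y''=R(Y)$, and extend it by zero. Then $\langle\varphi_Y\rangle=1$ and $\nu_0\|\varphi_Y'\|^2=R(Y)$. The map $Y\mapsto\varphi_Y$ is continuous in $H^1$. Fix a small $\ka'\le\ka$, independent of $a$. A partition of unity in $Y$ gives a smooth function $\varphi(y_2,Y)$, compactly supported in $\{y_2\in O_Y,\ |Y|\le2\}$, with
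\[
\langle\varphi(\cdot,Y)\rangle=1,\qquad\|\varphi(\cdot,Y)-\varphi_Y\|_{H^1}\le\ka'.
\]
For small $a$ it vanishes on the rods.

Let $E$ be the union of the strips of half-width $a$ around the rows of rods. Choose a bounded solenoidal field $\phi^\perp$ which vanishes on the rods, equals $(0,1)$ outside $E$, has mean $(0,1)$, and satisfies $|\na\phi^\perp|\le C/a$. We test \eqref{cellp} by
\[
\phi=\big(e_1\varphi(y_2,\hat Y),\,0\big)+A^{-1}\phi^\perp,
\]
which has mean $e=(e_1,A^{-1})$. This gives
\[
\hat\cP=\frac d{dt}\langle\varrho v\cdot\phi\rangle-\langle\varrho v\cdot(\phi_t+Av\cdot\na\phi)\rangle+\nu_0\langle\na v:\na\phi\rangle .
\]
The material derivative of $\varphi$ is
\[
(\partial_Y\varphi+\partial_2\varphi)\,\partial_t\hat Y+A(v_2-\langle v_2\rangle)\partial_2\varphi .
\]
By \eqref{shift}, the norm of $\sigma$ on the support of $\varphi$ is at most $CD^2a^{1/4}$. Moreover $\|v1_E\|\le Ca\|\na v\|$ and $A^{-1}\|\na\phi^\perp\|\le Ca^{1/4}$. Consequently
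\begin{equation}\label{id}
\hat\cP=\frac d{dt}\langle\varrho v\cdot\phi\rangle+\nu_0\langle\partial_2v_1\,\partial_2\varphi\rangle+o_a\big(\|\na v\|+\|\na v\|^2\big),
\end{equation}
where $|\langle\varrho v\cdot\phi\rangle|\le o_a\min\{\|\sigma v\|,\|\na v\|\}$.

If $|\hat Y|\le1+\ka$, then by \eqref{RY} the middle term of \eqref{id} is at most $2\ka\sqrt{\nu_0}\|\na v\|$. Multiply by $\vartheta$, integrate the first term by parts, and use \eqref{cen}. This proves \eqref{open}.

For the second assertion, let $\bar v(y_2)$ be the average of $v_1$ over $y_1$. Integration by parts on the components of $O_{\hat Y}$ gives
\[
\big|\nu_0\langle\bar v'\varphi_{\hat Y}'\rangle-R(\hat Y)\langle v_1\rangle\big|\le C\sup_{y_2\notin O_{\hat Y}}|\bar v| .
\]
On the rows of rods, $|\bar v|\le C\sqrt a\,\|\na v\|$. Outside the translated slot, \eqref{shift} gives
\[
\|\bar v\|_{L^1}\le CD^{-1}\|\sigma v\|+o_a\|\na v\| .
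\]
Interpolating with the $H^1$ norm, we see that the supremum above is $o_a(\|\sigma v\|+\|\na v\|)$. Finally $\langle v_1\rangle=e_1\partial_t\hat Y$, with $e_1=1+o_a$. Integrating \eqref{id} in time, we obtain
\[
\Big|\int_0^t\hat\cP-\Phi(\hat Y(t))\Big|\le C\ka'+o_a .
\]
Choosing first $\ka'$ and then $a$ small makes the right side at most $\ka/2$. \hfill$\Box$

\end{document}
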